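# Approximating Capacitated Facility Location in Low Dimensional Metrics

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a deterministic polynomial time approximation scheme for facility location with arbitrary hard capacities and opening costs in metrics of constant doubling dimension. No capacity is violated, and the exponent of $n$ in the running time is an absolute constant. The scheme applies whenever the cost of each facility is a nondecreasing function of its load. Earlier schemes for this problem took quasi-polynomial time, even in the Euclidean plane. For capacitated $k$-median we obtain a $(1+\varepsilon)$-approximation that violates no constraint, in time quasi-polynomial in $k$ and polynomial in $n$.

## 1 Introduction

Suppose a set of clients has to be served from a set of candidate sites. Opening a site costs money, serving a client costs its distance to the site, and each site can handle only so many clients. Minimizing the total cost is the *capacitated facility location* problem. Capacities make it less local than its uncapacitated relative. A client need not go to the nearest open site, and closing one site may displace a long chain of clients.

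In general metrics, local search gives a constant factor approximation [KPR00, PTW01, BGG12]. This remains true for *universal facility location*, in which each site has an arbitrary nondecreasing cost as a function of its load [MP03]. There is no polynomial time approximation scheme (PTAS) unless P = NP, even without capacities [GK99]. It is therefore natural to restrict the metric. A metric has *doubling dimension* $\dim$ if every ball can be covered by $2^{\dim}$ balls of half the radius. Every $d$-dimensional normed space has doubling dimension $O(d)$.

Without capacities, low dimension is well understood. Arora, Raghavan and Rao [ARR98] gave a PTAS in the plane. For doubling metrics, Talwar [Tal04] gave a quasi-polynomial scheme, Friggstad, Rezapour and Salavatipour [FRS19] gave a PTAS, and Cohen-Addad, Feldmann and Saulpic [CFS21] reached near linear time.

With capacities, less is known. The scheme of [ARR98] takes quasi-polynomial time and overloads the facilities slightly. For $k$-median with *uniform* capacities, Cohen-Addad [CA20] gave a PTAS in the plane and a quasi-polynomial scheme in doubling metrics. Arbitrary capacities can be handled in quasi-polynomial time by embedding the metric into graphs of polylogarithmic treewidth [Tal04]; see [CLPP23], where this approach is carried out for minor-free metrics. Recently, Cheng, Mo and Ding [CMD26] gave constant factor approximations for capacitated clustering in low dimension that use $(1+\varepsilon)k$ centers. To our knowledge, the existence of a PTAS for capacitated facility location was open even in the plane.

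The quasi-polynomial bounds have a common source. The algorithms decompose the space hierarchically, and let the assignment cross the boundary of a cell only at a few *portals*. An assignment edge pays for a detour, in expectation, at each of $\Theta(\log n)$ levels. A cell therefore needs polylogarithmically many portals, and the dynamic program is exponential in their number.

**Our results.** We show that it is enough to pay on $O(\log\log n)$ levels.

**Capacitated facility location.** In Section 4 we obtain a deterministic $(1+\varepsilon)$-approximation for universal facility location, with running time
$$2^{(2^{\dim}/\varepsilon)^{O(\dim)}}\, n^{O(1)}.$$
This includes hard and soft capacities, with arbitrary capacities and opening costs, and it applies to $\mathbb R^d$ for every fixed $d$.

**Capacitated $k$-median.** In Section 5 we add the requirement that at most $k$ facilities are used. The running time becomes $2^{(2^{\dim}\log(2k)/\varepsilon)^{O(\dim)}}n^{O(1)}$. Earlier schemes for arbitrary capacities were quasi-polynomial in $n$, or exponential in $k$ [CL19].

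**Technique.** Our outline resembles that of Har-Peled and Mendel [HM06]. They organize a doubling metric by a hierarchy of nets, use a crude $\mathrm{poly}(n)$-approximation to confine the work to $O(\log n)$ levels, and then boost the approximation on those levels.

Our dynamic program computes only the *difference* between the current solution and a better one. This difference consists of routes along which clients displace one another. The main new step is to rearrange the routes so that the middle of a long route stays away from the ends of much shorter routes. The cells there need not be subdivided, since an exact flow computation handles them. Hence a route pays almost nothing on levels far below its length. On levels far above its length, a route pays only if it starts very close to a cell boundary, and we can afford to cancel all such routes.

Several ingredients are borrowed. Portals are due to Arora [Aro98], and partitions by balls of random radius come from [CKR05, Tal04]. Decomposing the difference of two solutions into paths is standard in local search [KPR00, PTW01]. Keeping the badly cut facilities of a known solution, and iterating to improve that solution, are ideas from [CFS21]. Rounded counts at portals appear in earlier schemes for capacitated problems, such as [DM15].

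## 2 Preliminaries

An instance consists of a set $\mathcal C$ of clients, a set $\mathcal F$ of facilities, and a distance $d$ on their disjoint union $X$. Let $n=|X|$. Distinct elements may be at distance zero. Each facility $i$ has a nondecreasing function $f_i:\{0,\dots,|\mathcal C|\}\to[0,\infty]$ with $f_i(0)=0$.

A *solution* is a map $\sigma:\mathcal C\to\mathcal F$. The *load* of $i$ is $|\sigma^{-1}(i)|$, and
$$\mathrm{cost}(\sigma)=\sum_{i\in\mathcal F} f_i\big(|\sigma^{-1}(i)|\big)+\sum_{c\in\mathcal C}d(c,\sigma(c)).$$
The second sum is the *connection cost*. The minimum cost is denoted by $\mathrm{OPT}$.

A facility with opening cost $o_i$ and hard capacity $u_i$ has $f_i(x)=o_i$ for $1\le x\le u_i$, and $f_i(x)=\infty$ for $x>u_i$. Soft capacities correspond to $f_i(x)=o_i\lceil x/u_i\rceil$.

Logarithms are in base 2, and we assume $\dim\ge1$. The doubling property is used only through the following standard consequence.

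> **Packing bound.** For $0<r\le R$, a set of diameter at most $R$ whose pairwise distances exceed $r$ has at most $(2R/r)^{O(\dim)}$ elements.

### 2.1 Nets and cells

An *$r$-net* of a set $Y$ is a subset whose pairwise distances exceed $r$, and which has a point within distance $r$ of every point of $Y$. It can be found greedily.

Suppose that $\mathrm{diam}(X)\le 2^L$. For $j=0,\dots,L$, fix an ordered $2^j$-net $N_j$ of $X$. Note that $N_L$ is a single point. Given $\beta\in[1,2]$, the *$j$-label* of $x$ is the first $y\in N_j$ with $d(x,y)\le\beta2^j$. A *cell of level $j$* is a maximal set of points whose labels agree on all of the levels $j,\dots,L$. Cells of different levels are considered distinct even if they are equal as sets.

The cells form a tree with root $X$. A cell of level $j$ has diameter at most $4\cdot2^j$, and by the packing bound it has $2^{O(\dim)}$ children. The labels change only when some $\beta 2^j$ reaches a distance of $X$. Hence there are $O(Ln^2)$ different labelings, and they can be enumerated.

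A set is *cut at level $j$* if two of its points have different $j$-labels. Let $\mathbf b(x,r)$ be the closed ball of radius $r$ around $x$, and put
$$\kappa=2\max_{x,j}\,\big|N_j\cap\mathbf b(x,3\cdot2^j)\big|.$$
Then $2\le\kappa\le2^{O(\dim)}$.

**Lemma 2.1.** *If $\beta$ is uniform in $[1,2]$, then $\mathbf b(x,r)$ is cut at level $j$ with probability at most $\kappa r/2^j$.*

*Proof.* We may assume $r<2^j$. If the ball is cut, then some $y\in N_j$ is within distance $\beta2^j$ of one of its points and not of another. Thus $|d(x,y)-\beta2^j|\le r$. Such a point $y$ lies in $\mathbf b(x,3\cdot 2^j)$, and for each $y$ this event has probability at most $2r/2^j$. ∎

### 2.2 Charges

A *charge* is a function $\mu:X\to\mathbb Z$. Its *total* is $\sum_x\mu(x)$, and it is *neutral* if the total is zero. Let $\delta_x$ be the unit charge at $x$. For neutral $\mu$, let $\mathrm{EMD}(\mu)$ be the minimum cost of matching its positive units to its negative units. By the triangle inequality, $\mathrm{EMD}$ is subadditive.

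Fix a solution $\sigma$ with load vector $\ell$. Write $w(c)=d(c,\sigma(c))$ and $w(S)=\sum_{c\in S}w(c)$. For $S\subseteq\mathcal C$ and neutral $\mu$, define
$$M_S(\mu)=\min_{S'\subseteq S}\Big[\mathrm{EMD}\Big(\mu+\sum_{c\in S'}(\delta_c-\delta_{\sigma(c)})\Big)-w(S')\Big].$$
This is the cost of settling $\mu$ when the clients of $S$ may be detached from their facilities, with a refund. Note that $M_\emptyset=\mathrm{EMD}$.

**Lemma 2.2.**

1. *$M_S(\mu)$ can be computed by one minimum cost flow computation.*
2. *If $S_1\cap S_2=\emptyset$, then $M_{S_1\cup S_2}(\mu_1+\mu_2)\le M_{S_1}(\mu_1)+M_{S_2}(\mu_2)$.*
3. *Let $\ell':\mathcal F\to\mathbb Z_{\ge0}$ have total $|\mathcal C|$. The cheapest solution with loads $\ell'$ has connection cost at most $w(\mathcal C)+M_{\mathcal C}(\ell-\ell')$.*

*Proof.* For (1), use supplies $\mu$ and an uncapacitated arc of cost $d(x,y)$ for every ordered pair $(x,y)$. For each $c\in S$, add an arc $\sigma(c)\to c$ of capacity $1$ and cost $-w(c)$. This flow problem has an integral optimum.

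Part (2) follows from the subadditivity of $\mathrm{EMD}$.

For (3), the connection cost in question is $\mathrm{EMD}(\sum_c\delta_c-\ell')$. For every $S'\subseteq \mathcal C$,
$$\sum_c\delta_c-\ell'=\sum_{c\notin S'}(\delta_c-\delta_{\sigma(c)})+\Big[\ell-\ell'+\sum_{c\in S'}(\delta_c-\delta_{\sigma(c)})\Big].$$
The first sum has $\mathrm{EMD}$ at most $w(\mathcal C)-w(S')$, and the claim follows. ∎

### 2.3 The model of computation

The distances and the functions $f_i$ are given as tables. We count arithmetic operations, and solve flow problems in strongly polynomial time [Orl93]. For rational input, all the numbers that arise have polynomial bit length. The algorithms do not need to know $\dim$.

## 3 Improving a Solution

The core of the scheme is the following theorem. It is useful when the distances are scaled so that an additive error of $O(n)$ is negligible.

**Theorem 3.1.** *Let $L\ge\max\{2,\log n\}$ be an integer with $\mathrm{diam}(X)\le2^L$, let $0<\varepsilon\le1$, and put*
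$$K=\big\lceil\log(\kappa(L+1)/\varepsilon)\big\rceil,\qquad P=\lceil\kappa K/\varepsilon\rceil .$$
*Given a solution $\sigma$ of cost at most $U<\infty$, one can compute a solution of cost at most $\mathrm{OPT}+c_0(\varepsilon U+n)$ in time $2^{P^{O(\dim)}}(nL)^{O(1)}$. Here $c_0\ge 1$ is an absolute constant.*

In Section 3.1 we describe an optimal solution by routes relative to $\sigma$, and in Section 3.2 we rearrange these routes. In Section 3.3 we use them to prune the tree of cells. These three steps belong to the analysis only. The algorithm is given in Section 3.4, and in Section 3.5 we compare its output with the routes.

We first replace $\sigma$ by a cheapest solution with the same loads, which is a flow computation. From now on $\ell$, $w$ and $M_S$ refer to this solution.

### 3.1 Routes and plans

Write $\bar x=\sigma(x)$ if $x$ is a client, and $\bar x=x$ if $x$ is a facility.

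**Definition 3.2.** A *route* is a sequence $\pi=(a_0,\dots,a_{t+1})$ with $t\ge0$. Its *origin* $a_0$ and its *destination* $a_{t+1}$ are facilities, called its *ends*, and $a_1,\dots,a_t$ are clients. The pairs $(a_s,a_{s+1})$ are its *hops*. Its *length* and *price* are
$$|\pi|=\sum_{s=0}^{t}d(a_s,a_{s+1}),\qquad \mathrm{price}(\pi)=\sum_{s=0}^{t}d(a_s,\bar a_{s+1})-\sum_{s=1}^{t}w(a_s).$$

One should think of a unit of load that leaves the origin and takes the place of $a_1$. Then $a_1$ takes the place of $a_2$, and so on, until $a_t$ moves to the destination.

**Definition 3.3.** A *plan* is a multiset $\Pi$ of routes with three properties:

- Each client appears at most once in $\Pi$.
- No facility is both an origin and a destination.
- Each facility $i$ is the origin of at most $\ell(i)$ routes.

The load $\ell_\Pi(i)$ is $\ell(i)$, minus the number of routes starting at $i$, plus the number ending at $i$. The cost of the plan is
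$$\mathrm{cost}(\Pi)=\sum_i f_i(\ell_\Pi(i))+w(\mathcal C)+\sum_{\pi\in\Pi}\mathrm{price}(\pi).$$

A plan has at most $n$ routes and at most $2n$ hops. Fix an optimal solution $\sigma^*$, with loads $\ell^*$.

**Lemma 3.4.** *There is a plan with loads $\ell^*$, cost at most $\mathrm{OPT}$, and total length at most $2U$.*

*Proof.* Form a directed multigraph on $\mathcal F$ with an arc $\sigma(c)\to\sigma^*(c)$ for each client $c$. Decompose it into cycles and paths, so that exactly $\max\{\ell(i)-\ell^*(i),0\}$ paths start at $i$ and exactly $\max\{\ell^*(i)-\ell(i),0\}$ paths end there.

A path whose arcs come from $c_1,\dots,c_t$ gives the route $(\sigma(c_1),c_1,\dots,c_t,\sigma^*(c_t))$. Since $\sigma(c_{s+1})=\sigma^*(c_s)$, its price is $\sum_s\big(d(c_s,\sigma^*(c_s))-w(c_s)\big)$. Its length is at most $\sum_s\big(d(c_s,\sigma^*(c_s))+w(c_s)\big)$. The total length is thus at most $\mathrm{OPT}+U\le2U$.

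Switching the clients of a cycle from $\sigma$ to $\sigma^*$ preserves the loads $\ell$, so it cannot reduce the cost of $\sigma$. Leaving the cycles out therefore gives a plan of cost at most $\mathrm{OPT}$. ∎

### 3.2 Separating long routes from short ones

Let $\eta=\varepsilon/(8L^2)$. Consider a route $\pi=(a_0,\dots,a_{t+1})$, and let $h_s$ be the length of its prefix ending at $a_s$. The point $a_s$ is *central* if
$$|\pi|\ge1\qquad\text{and}\qquad |\pi|/L\le h_s\le|\pi|-|\pi|/L .$$
A central point is necessarily a client. A *conflict* in a plan consists of a central point $a_s$ of a route $\pi$, and a route $\pi'$ with origin $b_0$, such that
$$|\pi'|+d(a_s,b_0)\le\eta|\pi| .$$

**Lemma 3.5.** *There is a plan $\Pi_1$ without conflicts that has loads $\ell^*$, cost at most $\mathrm{OPT}+8\varepsilon U$, and total length at most $10U$.*

*Proof.* Start with the plan of Lemma 3.4, and consider the potential $\Psi=\sum_\pi|\pi|^{1+1/L}$. Each route has length at most $n2^L\le4^L$, so initially $\Psi\le8U$.

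Suppose there is a conflict, and write $\pi'=(b_0,\dots,b_{t'+1})$ and $\Lambda=|\pi|$. We have $\pi'\ne\pi$, because $\eta<1$. Replace the two routes by
$$\pi_1=(a_0,\dots,a_s,b_1,\dots,b_{t'+1}),\qquad \pi_2=(b_0,a_{s+1},\dots,a_{t+1}).$$
The origins, the destinations and the clients used are the same as before. So the result is a plan with the same loads. Only two hops have changed, and in each of them the first point moved by $d(a_s,b_0)\le\eta\Lambda$. The cost and the total length therefore grow by at most $2\eta\Lambda$.

The new lengths satisfy $|\pi_1|\le h_s+\eta\Lambda$ and $|\pi_2|\le\Lambda-h_s+\eta\Lambda$. Their sum is at most $(1+2\eta)\Lambda$. Since $a_s$ is central and $\eta\le 1/(2L)$, each of them is at most $(1-\frac1{2L})\Lambda$. Using $(1-y)^{1/L}\le1-y/L$, we get
$$|\pi_1|^{1+1/L}+|\pi_2|^{1+1/L}\le(1+2\eta)\Big(1-\frac1{2L^2}\Big)\Lambda^{1+1/L}\le\Big(1-\frac1{4L^2}\Big)\Lambda^{1+1/L}.$$
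As $\Lambda\ge1$, the potential drops by at least $\Lambda/(4L^2)$.

Repeating this step thus ends in a plan without conflicts. The values of $\Lambda$ over all the steps sum to at most $32L^2U$. Hence the cost and the total length grow by at most $64\eta L^2U=8\varepsilon U$. ∎

### 3.3 Pruning the tree

Choose $\beta$ uniformly in $[1,2]$. Note that $\Pi_1$ does not depend on $\beta$.

A facility $i$ is *bad* if $\mathbf b(i,2^{j-K})$ is cut at level $j$ for some $j\in\{0,\dots,L\}$. By Lemma 2.1, this happens with probability at most $(L+1)\kappa2^{-K}\le\varepsilon$. Let $\Pi$ be the plan obtained from $\Pi_1$ by deleting all the routes whose origin is bad.

**Lemma 3.6.** $\mathbb E[\mathrm{cost}(\Pi)]\le\mathrm{OPT}+9\varepsilon U$.

*Proof.* The load of a destination can only decrease, and by monotonicity so can its cost. The load of a bad origin $i$ returns to $\ell(i)$, which costs $f_i(\ell(i))$. Deleting a route raises the sum of the prices by at most the sum of $w(c)$ over its clients.

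Charge these amounts to the origins. Over all origins of $\Pi_1$ they sum to at most $\mathrm{cost}(\sigma)\le U$, and each is paid with probability at most $\varepsilon$. ∎

A cell of level $j\ge1$ is *split* if it contains an end of a route $\pi\in\Pi$ with $|\pi|<2^j/\varepsilon$. The parent of a split cell is split. The *pruned tree* $\mathcal T$ consists of the root and the children of all split cells.

Let $j(i)$ be the level of the leaf of $\mathcal T$ that contains the facility $i$. If $i$ is an end of $\pi\in\Pi$, then either $j(i)=0$ or $2^{j(i)}\le\varepsilon|\pi|$. Consequently,
$$\sum_{\pi\in\Pi}\ \sum_{i\text{ an end of }\pi}2^{j(i)}\le20\varepsilon U+2n. \tag{1}$$

For a hop of $\Pi$, consider the lowest cell that contains both of its points. If this cell is split and has level $j$, the hop pays a *toll* of $2^j$. Otherwise it pays nothing. Let $\mathrm{Toll}$ be the sum of all the tolls.

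The next lemma is where a factor of $L$ is replaced by $K$.

**Lemma 3.7.** $\mathbb E[\mathrm{Toll}]=O(\kappa KU)$.

*Proof.* Fix a route $\pi\in\Pi_1$ of length $\Lambda>0$; routes of length zero pay nothing. Fix a hop $(a,a')$ of $\pi$, of length $x$. If the hop pays $2^j$, then $a$ and $a'$ have different $(j-1)$-labels. By Lemma 2.1 this has probability at most $2\kappa x/2^j$. So every level contributes at most $2\kappa x$ to the expected toll of the hop. It remains to bound the number of levels that can contribute.

Call the hop *exceptional* if $\Lambda\ge1$, $x<\Lambda/L$, and $a$ is not central. The exceptional hops have total length at most $2\Lambda/L$ at the beginning of $\pi$, and at most $\Lambda/L$ at its end. Over all $L$ levels they contribute at most $6\kappa\Lambda$.

Now suppose that $\pi\in\Pi$, and that a hop which is not exceptional pays $2^j$. We claim that
$$\frac{\varepsilon\eta}{6}\,\Lambda<2^j<2^{K+1}\Lambda . \tag{2}$$

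For the upper bound, $\pi$ lies in the ball of radius $\Lambda$ around its origin. This ball is cut at level $j-1$, and the origin is not bad. Hence $\Lambda>2^{j-1-K}$.

The lower bound is trivial if $\Lambda<1$. If $x\ge\Lambda/L$, it follows from $x\le4\cdot2^j$. In the remaining case $a$ is central. It lies in a split cell of level $j$, which contains an end of a route $\pi'$ with $|\pi'|<2^j/\varepsilon$. The origin $b_0$ of $\pi'$ satisfies $d(a,b_0)\le4\cdot2^j+|\pi'|$. Since $\Pi_1$ has no conflict,
$$\eta\Lambda<|\pi'|+d(a,b_0)\le6\cdot2^j/\varepsilon .$$
This proves (2).

The range (2) does not depend on $\beta$. It contains at most $K+2+\log(48L^2/\varepsilon^2)=O(K)$ levels. Thus $\pi$ pays $O(\kappa K\Lambda)$ in expectation, and the lengths of the routes sum to at most $10U$. ∎

### 3.4 The dynamic program

Fix $\beta$. For a cell $C$ of level $j$, choose a *center* $z_C\in C$, and let $C^+$ be the set of points within distance $2^j$ of $C$. The diameter of $C^+$ is at most $6\cdot2^j$. Moreover, $A^+\subseteq C^+$ for every child $A$ of $C$.

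The *portals* of $C$ are the points of a $(2^j/P)$-net of $C^+$. Let $B=P^{O(\dim)}$ be the largest number of portals of any cell, and let $Q=BP$.

A *state* of $C$ is a pair $(v,r)$ of the following form:

- $v$ is a charge on the portals of $C$. For some power of two $q$ with $1\le q\le4n$, all its values are multiples of $q$ of absolute value at most $qQ$.
- $r$ is an integer with $|r|\le2n$.

The state means that $C$ hands the charge $v+r\delta_{z_C}$ to its parent. The part $v$ has few possible values, and $r$ keeps the total exact.

A facility $i$ is treated as a degenerate cell with center $z_i=i$. Its states are the pairs $(0,r)$ with $0\le\ell(i)-r\le|\mathcal C|$, and we set
$$D(i,0,r)=f_i(\ell(i)-r).$$

The *level* $t(c)$ of a client is the least integer $j\ge0$ with $w(c)\le2^j$. A cell $C$ of level $j$ can be processed in two modes. Each mode specifies a set of *parts* and a set $S_C$ of clients.

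- **Stop.** The parts are the facilities in $C$, and $S_C=\{c\in C\cap\mathcal C: t(c)\le j\}$.
- **Descend** (if $j\ge1$). The parts are the children of $C$, and $S_C=\{c\in C\cap\mathcal C:t(c)=j\}$.

We define $D(C,v,r)$ as the minimum of
$$\sum_A\Big[D(A,v_A,r_A)+|r_A|\,d(z_A,z_C)\Big]+M_{S_C}\Big(\sum_Av_A-v+\Big(\sum_Ar_A-r\Big)\delta_{z_C}\Big). \tag{3}$$
The minimum is taken over the mode and over the states $(v_A,r_A)$ of the parts $A$, subject to the argument of $M_{S_C}$ being neutral. An empty minimum is $\infty$. Below, $D(X,0,0)$ refers to the root.

**Lemma 3.8.** *In time $2^{P^{O(\dim)}}(nL)^{O(1)}$ one can compute the table $D$, and a solution of cost at most $D(X,0,0)+w(\mathcal C)$.*

*Proof.* We claim that every finite entry $D(C,v,r)$, for $C$ of level $j$, yields loads $\ell'$ for the facilities of $C$ such that
$$D(C,v,r)\ge\sum_{i\in C\cap\mathcal F}f_i(\ell'(i))+M_{\{c\in C\cap\mathcal C\,:\,t(c)\le j\}}\Big(\sum_{i\in C\cap\mathcal F}(\ell(i)-\ell'(i))\delta_i-v-r\delta_{z_C}\Big).$$
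For a facility the corresponding statement holds with the empty set of clients and the zero charge.

For a cell, add the inequalities of its parts. Write $|r_A|d(z_A,z_C)$ as $M_\emptyset(r_A\delta_{z_A}-r_A\delta_{z_C})$, and apply Lemma 2.2(2) to all the terms of (3). The sets of clients involved are disjoint, and the charges add up to the one in the claim. At the root, Lemma 2.2(3) then gives the required solution.

We turn to the running time. A cell has $V=O(\log n)\cdot(2Q+1)^B$ possible charges $v$. This is $2^{P^{O(\dim)}}$, since $P\ge K\ge\log\log n$.

To evaluate (3), enumerate the charges $v_A$. There are $V^{2^{O(\dim)}}$ choices when descending, and a single choice when stopping. Neutrality now determines $\sum_Ar_A$. So the last term of (3) is fixed, and it takes one flow computation. The first sum is minimized, for the given value of $\sum_Ar_A$, by the usual knapsack recursion over the parts, in $n^{O(1)}$ time. Finally, there are at most $n(L+1)$ cells. ∎

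### 3.5 Bounding the value of the dynamic program

**Lemma 3.9.** *For every $\beta$,*
$$D(X,0,0)+w(\mathcal C)\le\mathrm{cost}(\Pi)+O\big((\mathrm{Toll}+U)/P+\varepsilon U+n\big).$$

*Proof.* We descend at the split cells and stop at the leaves of $\mathcal T$. Attach to each leaf its facilities as children, and call the resulting tree $\mathcal T'$. The children of a cell in $\mathcal T'$ are now exactly its parts.

Every point of $X$ has an *owner* in $\mathcal T'$. A facility owns itself, and a client $c$ is owned by the unique cell $C$ of $\mathcal T$ with $c\in S_C$. If the owner of $x$ is in the subtree of a cell $C$, then $x\in C$ and $\bar x\in C^+$.

For $y\in C^+$, let $[y]_C$ be a portal of $C$ nearest to $y$. For a facility, let $[i]_i=i$.

A hop $(a,a')$ *leaves* a node $A$ of $\mathcal T'$ if the subtree of $A$ contains the owner of $a$ but not the owner of $a'$. It *enters* $A$ in the opposite case. Let $m_A\le2n$ be the number of hops that leave or enter $A$, and put
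$$e_A=\sum_{(a,a')\text{ leaves }A}\delta_{[a]_A}\ -\sum_{(a,a')\text{ enters }A}\delta_{[\bar a']_A},\qquad W=\sum_{C\in\mathcal T}m_C\,2^{\mathrm{level}(C)} .$$
For a facility $i$ we have $e_i=(\ell(i)-\ell_\Pi(i))\delta_i$, and $m_i$ is the number of routes with an end at $i$. For the root we have $m_X=0$.

**Using the exact charges.** We first show that
$$\sum_{C\in\mathcal T}M_{S_C}\Big(\sum_{A\text{ a part of }C}e_A-e_C\Big)\le\sum_{\pi\in\Pi}\mathrm{price}(\pi)+2W/P. \tag{4}$$

Consider a hop $(a,a')$, and the path $A_0,\dots,A_m$ in $\mathcal T'$ from the owner of $a$ to the owner of $a'$. Let $A$ be the lower node of the $s$th edge of this path. Put $y_s=[a]_A$ if the hop leaves $A$, and $y_s=[\bar a']_A$ if it enters $A$. Also put $y_0=a$ and $y_{m+1}=\bar a'$. Assign the *step* $(y_s,y_{s+1})$ to the node $A_s$. A step assigned to a facility goes from that facility to itself, and we ignore it.

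Let $S'_C$ be the set of clients of $S_C$ that lie on routes. Each of them is the first point of one hop and the second point of one hop. It follows that for every cell $C$ of $\mathcal T$,
$$\sum_Ae_A-e_C+\sum_{c\in S'_C}(\delta_c-\delta_{\sigma(c)})=\sum_{(y,y')\text{ assigned to }C}(\delta_y-\delta_{y'}).$$
Thus the term of $C$ in (4) is well defined, and is at most the total length of its steps minus $w(S'_C)$.

The steps of one hop form a walk from $a$ to $\bar a'$. Its length is at most $d(a,\bar a')$, plus $2\cdot2^{\mathrm{level}(C)}/P$ for each cell $C$ that the hop leaves or enters. Summing over the hops gives (4).

**Rounding the charges.** For a cell $C$ of $\mathcal T$, let $q\ge1$ be the least power of two with $q\ge m_C/Q$. Obtain $v_C$ by rounding each value of $e_C$ toward zero to a multiple of $q$. Let $r_C$ be the total of $e_C-v_C$, and let $g_C=\|e_C-v_C\|_1$.

We have $|r_C|\le g_C\le m_C\le 2n$, so $(v_C,r_C)$ is a state. It is $(0,0)$ at the root. If $q=1$ then $g_C=0$, and otherwise $q<2m_C/Q$. In both cases
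$$g_C\le2m_CB/Q=2m_C/P .$$
For a facility, take $v_i=0$, $r_i=\ell(i)-\ell_\Pi(i)$ and $g_i=m_i$. Then $D(i,0,r_i)=f_i(\ell_\Pi(i))$.

Substitute these states into (3) at a cell $C$ of level $j$. The argument of $M_{S_C}$ equals
$$\Big(\sum_Ae_A-e_C\Big)-\sum_A\big(e_A-v_A-r_A\delta_{z_C}\big)+\big(e_C-v_C-r_C\delta_{z_C}\big).$$
The correction term of a part $A$ is neutral and supported in $C^+$, and its $\mathrm{EMD}$ is at most $6\cdot2^jg_A$. The same holds for the last term, with $g_C$. In addition, $|r_A|d(z_A,z_C)\le4\cdot2^jg_A$. By Lemma 2.2(2), the rounding costs at most $10\cdot2^j(g_C+\sum_Ag_A)$ at $C$.

Sum this over $\mathcal T$. The terms coming from cells add up to at most $60W/P$. By (1), the terms coming from facilities add up to at most $10(20\varepsilon U+2n)$. Together with (4), this yields
$$D(X,0,0)+w(\mathcal C)\le\mathrm{cost}(\Pi)+62W/P+200\varepsilon U+20n .$$

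**Bounding $W$.** Let $R$ be the highest node on the path of a hop. If $R$ is not a split cell, the hop leaves and enters no cell, and contributes nothing to $W$. Otherwise let $j\ge1$ be the level of $R$. The cells that the hop leaves or enters lie on two descending paths below $R$, so they contribute at most $2\cdot2^j$. There are two cases.

- $R$ owns one of the two points of the hop. This point is a client $c$ with $t(c)=j$, so $2^j<2w(c)$.
- The two points lie in different children of $R$. Then the hop pays the toll $2^j$.

Every client belongs to at most two hops. Hence $W\le2\,\mathrm{Toll}+8w(\mathcal C)\le 2\,\mathrm{Toll}+8U$, and the lemma follows. ∎

*Proof of Theorem 3.1.* Run the algorithm of Lemma 3.8 for each of the $O(Ln^2)$ labelings, and return the best solution found. Recall that $P\ge\kappa K/\varepsilon$. By Lemmas 3.6, 3.7 and 3.9, the average of $D(X,0,0)+w(\mathcal C)$ over $\beta$ is at most $\mathrm{OPT}+O(\varepsilon U+n)$. Some value of $\beta$ is at least as good as the average. ∎

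## 4 The Scheme for Arbitrary Spread

We now remove the assumptions on the scale of the distances. A crude solution tells us which scales matter.

### 4.1 A crude solution

**Lemma 4.1.** *Suppose $\mathrm{OPT}<\infty$. In polynomial time one can find a number $\tau\le\mathrm{OPT}$ and a solution of cost at most $n^2\tau$. The same holds if solutions may use at most $k$ facilities.*

*Proof.* Try each $\tau$ among zero, the distances, and the finite values of the functions $f_i$. Join two points if their distance is at most $\tau$. The *allowance* of $i$ is the largest $x$ with $f_i(x)\le\tau$.

In each connected component, pick facilities in decreasing order of allowance until they can take all the clients of the component. Accept $\tau$ if this succeeds in every component, with at most $k$ facilities in total when that limit is imposed. Any assignment within the components that respects the allowances of the picked facilities costs at most $|\mathcal F|\tau+|\mathcal C|n\tau\le n^2\tau$.

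The largest single distance or facility cost paid by an optimal solution is accepted. So the least accepted $\tau$ is at most $\mathrm{OPT}$. ∎

### 4.2 The algorithm

**Theorem 4.2.** *Let $0<\varepsilon\le1$. Given a feasible instance of universal facility location with $n$ clients and facilities in a metric of doubling dimension $\dim$, one can deterministically compute a solution of cost at most $(1+\varepsilon)\mathrm{OPT}$ in time*
$$2^{(2^{\dim}/\varepsilon)^{O(\dim)}}\,n^{O(1)} .$$
*In particular, capacitated facility location has a PTAS in metrics of constant doubling dimension.*

*Proof.* If $n<8c_0/\varepsilon$, try all the solutions. Otherwise apply Lemma 4.1. If $\tau=0$ we are done. If not, scale all costs and distances so that $\tau=n^2$. Now $\mathrm{OPT}\ge n^2$, and we hold a solution of cost $U_0\le n^4$.

Join two points if their distance is at most $n^4$, and let $X_1,X_2,\dots$ be the connected components. Each has diameter at most $n^5$. Keep the distances inside each component, and redefine the distance between a point of $X_a$ and a point of $X_b$, for $a\ne b$, to be $n^5|a-b|$. The triangle inequality still holds, and the diameter is at most $n^6$.

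The packing bound also still holds. Indeed, a set of diameter at most $R$ whose pairwise distances exceed $r$ meets at most $R/r+1$ components. The solutions of cost at most $n^4$ are the same before and after the change, and they have the same costs.

Let $L=\lceil6\log n\rceil$. Apply Theorem 3.1 repeatedly with parameter $\varepsilon/(8c_0)$, always keeping the better of the old and the new solution. Since $c_0n\le\varepsilon n^2/8\le\varepsilon\,\mathrm{OPT}/8$, the successive costs satisfy
$$U_{s+1}\le(1+\varepsilon/8)\,\mathrm{OPT}+(\varepsilon/8)\,U_s .$$
After $s=\lceil\log(2n^2/\varepsilon)\rceil$ rounds,
$$U_s\le\frac{1+\varepsilon/8}{1-\varepsilon/8}\,\mathrm{OPT}+2^{-s}n^2\,\mathrm{OPT}\le(1+\varepsilon)\,\mathrm{OPT}.$$

It remains to bound the running time. We have $P\le2^{O(\dim)}\varepsilon^{-2}\log\log n$. Use the inequalities $xy\le x^2+y^2$ and $y^m\le2^y+2^{O(m^2)}$, with $y=\log\log n$ in the second. They give
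$$P^{O(\dim)}\le(2^{\dim}/\varepsilon)^{O(\dim)}+\log n .$$
So each round takes the time stated in the theorem. ∎

## 5 Limiting the Number of Facilities

Suppose now that at most $k$ facilities may have positive load. When all finite values of the $f_i$ are zero, this is capacitated $k$-median. The only step of Section 3 that may use more facilities than $\sigma^*$ is the deletion of routes with a bad origin. A larger value of $K$ avoids this step.

**Theorem 5.1.** *In the setting of Theorem 4.2, with the additional constraint that at most $k$ facilities are used, one can deterministically compute a $(1+\varepsilon)$-approximation in time*
$$2^{(2^{\dim}\log(2k)/\varepsilon)^{O(\dim)}}\,n^{O(1)} .$$

*Proof.* We prove Theorem 3.1 for the constrained problem, with
$$K=\big\lceil\log(2k\kappa(L+1)/\varepsilon)\big\rceil$$
and with $P=\lceil\kappa K/\varepsilon\rceil$ as before. Both $\sigma$ and $\sigma^*$ now use at most $k$ facilities.

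Lemmas 3.4, 3.5 and 3.7 hold with the same proofs. Every origin has positive load in $\sigma$, so there are at most $k$ origins. Each is bad with probability at most $1/(2k)$. Hence $\Pi=\Pi_1$ with probability at least $1/2$. By Markov's inequality, $\mathrm{Toll}$ is at most three times its expectation with probability at least $2/3$. Some $\beta$ satisfies both conditions. For this $\beta$, the plan $\Pi$ has loads $\ell^*$ and cost at most $\mathrm{OPT}+8\varepsilon U$.

Add to each state the number of facilities of the cell that receive positive load. This number is additive over the parts, so it becomes a second coordinate in the knapsack recursion of Lemma 3.8. At the root, minimize over the counts up to $k$. The states built in Lemma 3.9 use the loads $\ell_\Pi=\ell^*$, so they respect this limit. The bound of Theorem 3.1 follows.

The proof of Theorem 4.2 now applies, starting from the constrained version of Lemma 4.1. This time $P\le2^{O(\dim)}\varepsilon^{-2}\log(2k)\log\log n$, which gives the stated running time. ∎

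## 6 Concluding Remarks

We have shown that hard capacities do not prevent a PTAS for facility location in low dimensional metrics. Monotonicity of the facility costs enters the improvement step only in Lemma 3.6, where a destination may lose load at no cost. Lower bounds on the loads violate this property, and our argument does not cover them.

Theorem 5.1 is a PTAS only for $k\le2^{(\log n)^{c/\dim}}$, where $c>0$ is an absolute constant. We do not obtain a PTAS for capacitated $k$-median with arbitrary capacities and arbitrary $k$. For that, one would have to close a facility for each bad origin that stays open.

Two questions about the running time also remain. Our dynamic program keeps the total charge of each cell exactly, and solves flow problems exactly. We do not know whether a near linear running time is possible. For the same reason, splittable integer demands are handled only in time polynomial in the total demand, by placing several clients at one point.
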